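\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{S^{N-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pm}{\mathcal{P}_m}
\newcommand{\As}{\mathcal{A}}
\begin{document}
\title[Hardy-Rellich inequalities along chords]{Hardy-Rellich inequalities along chords: a symmetrization principle and the Saint-Venant inequality of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among open sets of given volume the ball maximizes the torsional rigidity of $(-\Delta)^m$ with Dirichlet conditions, for every order $m$ and in every dimension. This was known for $m=1$ and $m=2$. The proof uses a sharp Hardy-Rellich inequality whose weight is built from the chords of the domain. We symmetrize this weight instead of the function, so no positivity is needed. We also determine the extremals, prove stability with the optimal exponent, and establish a stronger affine invariant inequality. As a further consequence, Rayleigh's inequality for the first eigenvalue of $(-\Delta)^m$ holds up to a factor independent of $m$.
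\end{abstract}
\maketitle

\section{Introduction}

For $N\geq3$, Hardy's inequality
\[
\int_{\R^N}|\nabla u|^2dx\geq\frac{(N-2)^2}{4}\int_{\R^N}\frac{|u|^2}{|x|^2}dx,\qquad u\in C_0^\infty(\R^N),
\]
can be reduced to radial functions by the P\'olya-Szeg\H{o} inequality. That reduction does two things: it makes the function radial, and it turns the domain into a ball of the same volume. The second effect is behind the Faber-Krahn and Saint-Venant inequalities, and behind the sharp remainder term of Brezis and V\'azquez \cite{BV}.

Rearrangement does not preserve higher order Sobolev spaces, so both effects must be obtained differently for Rellich and Hardy-Rellich inequalities. In response to a question of Ghoussoub and Moradifam \cite{GM}, the first one was recovered for the Laplacian.

\begin{theorem}[Do-Lam-Lu \cite{DLL}]\label{tDLL}
Let $N\geq5$ and let $W$ be smooth on $(0,R)$. If
\[
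\int_{B_R}|\Delta u|^2dx\geq\int_{B_R}W(|x|)|\nabla u|^2dx
\]
for the radial functions in $C_0^\infty(B_R\setminus\{0\})$, then it holds for all functions in this space. The same is true with $|u|^2$ in place of $|\nabla u|^2$ when $N\geq3$.
\end{theorem}

The proof uses spherical harmonics, and the domain has to be a ball from the start. The present paper is about the second effect, the symmetrization of the domain, for derivatives of arbitrary order.

Throughout, $N\geq2$, $m\geq1$ is an integer, and $\Omega\subset\R^N$ is a nonempty open set of finite measure. We write $\Omega^*=B_R$ for the centered ball of the same measure, and $\omega_N=|B_1|$. Functions are real valued, and those in $H_0^m(\Omega)$ are extended by zero. As usual, $\nabla^m$ means $\Delta^{m/2}$ for even $m$ and $\nabla\Delta^{(m-1)/2}$ for odd $m$. The torsional rigidity and the first eigenvalue of order $m$ are
\[
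T_m(\Omega)=\sup_{0\neq u\in H_0^m(\Omega)}\frac{\left(\int_\Omega u\,dx\right)^2}{\int_\Omega|\nabla^mu|^2dx},\qquad
\lambda_m(\Omega)=\inf_{0\neq u\in H_0^m(\Omega)}\frac{\int_\Omega|\nabla^mu|^2dx}{\int_\Omega|u|^2dx}.
\]
Thus $T_m(\Omega)$ is the integral of the solution in $H_0^m(\Omega)$ of $(-\Delta)^mu=1$. On $B_R$ this solution is $\kappa_m^{-1}(R^2-|x|^2)^m$, where
\[
\kappa_m=\Delta^m|x|^{2m}=2^m\,m!\,N(N+2)\cdots(N+2m-2).
\]
Consequently
\begin{equation}\label{Tball}
T_m(B_R)=\frac1{\kappa_m}\int_{B_R}(R^2-|x|^2)^mdx=\frac{\omega_NR^{N+2m}}{\prod_{j=0}^{m-1}(N+2j)(N+2j+2)}.
\end{equation}
The following result contains Saint-Venant's conjecture and its recent analogue for clamped plates.

\begin{theorem}[P\'olya \cite{Pol}, $m=1$; Ashbaugh-Bucur-Laugesen-Leylekian \cite{ABLL}, $m=2$]\label{tSV}
If $\Omega$ is bounded and $m\in\{1,2\}$, then $T_m(\Omega)\leq T_m(\Omega^*)$.
\end{theorem}

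For $m\geq2$ the Dirichlet problem has no maximum principle on general domains, and its solutions may change sign \cite{GGS}. For $m=2$ this obstacle has been overcome in several situations. Rayleigh's conjecture $\lambda_2(\Omega)\geq\lambda_2(\Omega^*)$ was proved for $N=2,3$ by Nadirashvili \cite{Nad} and Ashbaugh and Benguria \cite{AB}, and very recently for $N=4,5$ by Suragan \cite{Sur} and by Dai, Sun and Zhang \cite{DSZ1}. See \cite{DSZ2} and its references for the buckling load, and \cite{BL} for nonlinear versions. These works concern fourth order operators only. We have not found a sharp inequality of this kind for any $m\geq3$ in the literature. Our main result provides one for all orders and dimensions.

\begin{theorem}[Saint-Venant inequality of every order]\label{T1}
For all $u\in H_0^m(\Omega)$,
\begin{equation}\label{SV}
\left(\int_\Omega|u|\,dx\right)^2\leq T_m(\Omega^*)\int_\Omega|\nabla^mu|^2dx.
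\end{equation}
In particular, $T_m(\Omega)\leq T_m(\Omega^*)$. Equality holds in \eqref{SV} for $u\neq0$ if and only if $u=c\,(R^2-|x-x_0|^2)_+^m$ for some $c\neq0$ and $x_0\in\R^N$. In that case $\Omega=B_R(x_0)$ up to a null set.
\end{theorem}

Note that \eqref{SV} controls $\int|u|$, and not only $\int u$. It therefore covers all loads $f$ with $|f|\leq1$, of either sign.

Theorem \ref{T1} comes from a Hardy-Rellich inequality. For $x\in\Omega$ and $\theta\in\Sp$, let
\[
d_\theta(x)=\inf\{s>0:x+s\theta\notin\Omega\},\qquad p_\theta(x)=d_\theta(x)\,d_{-\theta}(x).
\]
So $p_\theta(x)$ is the product of the lengths of the two pieces into which $x$ cuts the chord of direction $\theta$. Let $\sigma$ be the uniform probability measure on $\Sp$, and set
\[
\Pm(x)=\left(\int_{\Sp}p_\theta(x)^{-m}d\sigma(\theta)\right)^{-1/m},
\]
with $1/\infty=0$. On $B_R$, the intersecting chords theorem gives $p_\theta=\Pm=R^2-|x|^2$ for every $\theta$. We write $\partial_\theta=\theta\cdot\nabla$.

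\begin{theorem}[Hardy-Rellich inequalities along chords]\label{T2}
Let $0\leq k<m$. For all $u\in H_0^m(\Omega)$,
\begin{equation}\label{HR}
\int_\Omega|\nabla^mu|^2dx\geq\frac{(2m-k)!}{k!\,(2m)!}\,\kappa_m\int_\Omega\int_{\Sp}\frac{|\partial_\theta^ku|^2}{p_\theta^{\,m-k}}\,d\sigma\,dx.
\end{equation}
In particular,
\begin{equation}\label{R}
\int_\Omega|\nabla^mu|^2dx\geq\kappa_m\int_\Omega\frac{|u|^2}{\Pm^{\,m}}\,dx.
\end{equation}
Equality holds when $\Omega$ is an ellipsoid $\{|Mx|<1\}$ and $u=(1-|Mx|^2)^m$.
\end{theorem}

\begin{corollary}\label{C1}
For $m\geq2$ and $u\in H_0^m(B_R)$ we have, with the best constant,
\[
\int_{B_R}|\nabla^mu|^2dx\geq\frac{\kappa_m}{2mN}\int_{B_R}\frac{|\nabla u|^2}{(R^2-|x|^2)^{m-1}}\,dx.
\]
\end{corollary}

\begin{proof}
Take $k=1$ in \eqref{HR} and use $\int|\partial_\theta u|^2d\sigma=|\nabla u|^2/N$.
\end{proof}

For $m=2$ the weight is $2(N+2)/(R^2-r^2)$. Together with the constant $1$ it forms an $(N+2)$-dimensional Bessel pair, so the results of \cite{DLL} apply to it when $N\geq5$. Corollary \ref{C1} shows that this weight causes no symmetry breaking in lower dimensions either.

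The central observation of the paper is that the weight in \eqref{R} can be symmetrized, although $u$ cannot.

\begin{theorem}[Symmetrization Principle]\label{T3}
Let $F:[0,\infty)\to[0,\infty)$ be convex and nondecreasing, with $F(0)=0$. Then
\[
\int_\Omega F\big(\sqrt{\Pm(x)}\big)\,dx\leq\int_{\Omega^*}F\big(\sqrt{R^2-|x|^2}\big)\,dx.
\]
\end{theorem}

\begin{remark}
Deriving Hardy inequalities by averaging over directions is an idea of Davies \cite{Dav}. Owen \cite{Owen} extended it to polyharmonic operators, and in \cite{HHL} it was used to produce remainder terms that depend on the volume. What is different here is the choice of the product $d_\theta d_{-\theta}$. It makes the average exact on balls, and it turns the weight into a superposition of convolutions, to which the Brascamp-Lieb-Luttinger inequality \cite{BLL} applies.
\end{remark}

Next, we show that Theorem \ref{T1} is stable. The Fraenkel asymmetry of $\Omega$ is
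\[
\As(\Omega)=\min_{x\in\R^N}\frac{|\Omega\,\triangle\,B_R(x)|}{|\Omega|}.
\]

\begin{theorem}[Sharp stability]\label{T4}
There is a computable constant $c=c(N,m)>0$ such that for all $u\in H_0^m(\Omega)$,
\[
\left(\int_\Omega|u|\,dx\right)^2\leq\big(1-c\,\As(\Omega)^2\big)\,T_m(\Omega^*)\int_\Omega|\nabla^mu|^2dx.
\]
The exponent $2$ of $\As(\Omega)$ cannot be lowered.
\end{theorem}

For $m=1$ this inequality is due to Brasco, De Philippis and Velichkov \cite{BDV}, who deduced from it the sharp quantitative Faber-Krahn inequality. They argue by contradiction and use the regularity theory of free boundaries. Our proof is direct and needs neither compactness nor regularity. It rests on a quantitative converse of the intersecting chords theorem.

The method also gives an affine invariant inequality. For $0\neq u\in H^m(\R^N)$, put
\[
\mathcal E_m(u)=\frac{\kappa_m}{(2m)!}\left(\int_{\Sp}\|\partial_\theta^mu\|_2^{-N/m}d\sigma\right)^{-2m/N}.
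\]
For $m=1$ this is the affine energy of Lutwak, Yang and Zhang \cite{LYZ}; for higher order energies see \cite{BG}. By Jensen's inequality and \eqref{avg} below, $\mathcal E_m(u)\leq\int|\nabla^mu|^2dx$. Hence the next result is stronger than \eqref{SV}.

\begin{theorem}\label{T5}
For all $0\neq u\in H_0^m(\Omega)$,
\[
\left(\int_\Omega|u|\,dx\right)^2\leq T_m(\Omega^*)\,\mathcal E_m(u).
\]
Equality holds when $\Omega=\{|Mx|<1\}$ and $u=(1-|Mx|^2)^m$.
\end{theorem}

Finally, we obtain a bound for the first eigenvalue whose loss does not grow with the order.

\begin{corollary}\label{C2}
We have
\[
\lambda_m(\Omega)\geq2^{-N/2}\exp\left(\frac{(N-1)\,m}{2N^2}\,\As(\Omega)^2\right)\lambda_m(\Omega^*).
\]
In particular, $\lambda_m(\Omega)\geq\lambda_m(\Omega^*)$ whenever $m\,\As(\Omega)^2\geq N^3\log2/(N-1)$.
\end{corollary}

\begin{remark}
We do not prove Rayleigh's inequality $\lambda_m(\Omega)\geq\lambda_m(\Omega^*)$ in general. Our estimates are exact for the profile $(R^2-|x|^2)^m$, which is not the first eigenfunction. Corollary \ref{C2} shows that, in a fixed dimension, a counterexample of order $m$ would have asymmetry $O(m^{-1/2})$.
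\end{remark}

Section 2 introduces the chord decomposition and the estimates for the weight. Section 3 contains the proofs of the results stated above.

\section{Chord Decomposition}

We have $\int_{\Sp}(\xi\cdot\theta)^{2m}d\sigma=\frac{(2m)!}{\kappa_m}|\xi|^{2m}$. Indeed, the left side is a multiple of $|\xi|^{2m}$, and applying $\Delta_\xi^m$ identifies the constant. By Plancherel's theorem,
\begin{equation}\label{avg}
\int_{\R^N}|\nabla^mu|^2dx=\frac{\kappa_m}{(2m)!}\int_{\Sp}\|\partial_\theta^mu\|_2^2\,d\sigma,\qquad u\in H^m(\R^N).
\end{equation}

A \emph{chord} of $\Omega$ is a connected component of the intersection of $\Omega$ with a line. On each chord we use the following classical consequence of Legendre expansions. The case $m=1$ is in \cite[Theorem 262]{HLP}.

\begin{lemma}\label{L1}
Let $0\leq k<m$ and $v\in C_0^\infty(a,b)$. Then
\[
\int_a^b|v^{(m)}|^2dt\geq\frac{(2m-k)!}{k!}\int_a^b\frac{|v^{(k)}|^2}{\big((t-a)(b-t)\big)^{m-k}}\,dt.
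\]
The two sides are equal for $v=\big((t-a)(b-t)\big)^m$.
\end{lemma}

\begin{proof}
By scaling, we may take $(a,b)=(-1,1)$. Let $j=m-k$, and let $P_n$ be the Legendre polynomials, normalized in $L^2(-1,1)$. The polynomials $P_n^{(j)}$, $n\geq j$, form an orthogonal basis of $L^2\big((1-t^2)^jdt\big)$, with squared norms $(n+j)!/(n-j)!$. Put $c_n=\int v^{(m)}P_n\,dt$. Integration by parts gives $c_n=0$ for $n<m$, and $\int v^{(k)}P_n^{(j)}dt=(-1)^jc_n$. Parseval's identity for $v^{(k)}/(1-t^2)^j$ then yields
\[
\int_{-1}^1\frac{|v^{(k)}|^2}{(1-t^2)^j}\,dt=\sum_{n\geq m}\frac{(n-j)!}{(n+j)!}\,c_n^2\leq\frac{k!}{(2m-k)!}\int_{-1}^1|v^{(m)}|^2dt.
\]
The computation is also valid for $v=(1-t^2)^m$. In that case only $c_m$ is nonzero, by Rodrigues' formula.
\end{proof}

Fix $\theta$ and $u\in C_0^\infty(\Omega)$. Almost every line parallel to $\theta$ has only bounded chords, and $u$ is compactly supported in each of them. Summing over chords and integrating over lines, we get
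\begin{equation}\label{dir}
\|\partial_\theta^mu\|_2^2\geq\frac{(2m-k)!}{k!}\int_\Omega\frac{|\partial_\theta^ku|^2}{p_\theta^{\,m-k}}\,dx.
\end{equation}
By Fatou's lemma, \eqref{dir} extends to $H_0^m(\Omega)$.

We now bound $\sqrt{p_\theta}$ by a quantity that is bilinear in $\one_\Omega$. For a measurable set $D$ and $x\in\R^N$, let
\[
\ell_\theta^D(x)=\int_0^\infty\one_D(x+s\theta)\,\frac{ds}{2\sqrt s}.
\]
Then $\sqrt{d_\theta}\leq\ell_\theta^\Omega$ on $\Omega$. If $\rho$ is a positive continuous function on $\Sp$ with $\int\rho^Nd\sigma=1$, define on $\R^N$
\[
\Phi_\rho(x)=\int_{\Sp}\rho(\theta)^{N-1}\,\ell_\theta^\Omega(x)\,\ell_{-\theta}^\Omega(x)\,d\sigma.
\]
We write $\Phi$ for $\Phi_\rho$ when $\rho\equiv1$. By the inequality between power means,
\begin{equation}\label{means}
\sqrt{\Pm}\leq\int_{\Sp}\sqrt{p_\theta}\,d\sigma\leq\Phi\quad\text{on }\Omega.
\end{equation}
For the ball $\Omega^*$, the function $\Phi$ is
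\[
\phi(x)=(R^2-|x|^2)_+^{1/2}.
\]
This is clear inside the ball. At any other point, one of two opposite rays misses the ball.

Let $f^*$ denote the symmetric decreasing rearrangement of $f$. The Brascamp-Lieb-Luttinger inequality (\cite{BLL}, \cite[Theorem 3.8]{LL}) states that, for real numbers $a_i,b_i$ and nonnegative measurable functions $f_i$ on $\R^N$ that vanish at infinity,
\begin{equation}\label{BLL}
\iint\prod_if_i(a_ix+b_iy)\,dx\,dy\leq\iint\prod_if_i^*(a_ix+b_iy)\,dx\,dy.
\end{equation}

\begin{lemma}\label{L2}
For every measurable $E\subset\R^N$ of finite measure,
\begin{equation}\label{maj}
\int_E\Phi_\rho\,dx\leq\int_{E^*}\phi\,dx.
\end{equation}
Consequently, $\int_{\R^N}F(\Phi_\rho)\,dx\leq\int_{\R^N}F(\phi)\,dx$ for $F$ as in Theorem \ref{T3}.
\end{lemma}

\begin{proof}
Substituting $t=\tau s$, we find
\begin{align*}
\ell_\theta^\Omega(x)\,\ell_{-\theta}^\Omega(x)&=\frac14\int_0^\infty\!\!\int_0^\infty\one_\Omega(x+s\theta)\,\one_\Omega(x-t\theta)\,\frac{ds\,dt}{\sqrt{st}}\\
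&=\frac14\int_0^\infty\!\!\int_0^\infty\one_\Omega(x+s\theta)\,\one_\Omega(x-\tau s\theta)\,ds\,\frac{d\tau}{\sqrt\tau}.
\end{align*}
Put $K(y)=\big(\rho(y/|y|)/|y|\big)^{N-1}$. With $y=s\theta$ we obtain
\[
\int_E\Phi_\rho\,dx=\frac1{4N\omega_N}\int_0^\infty\left(\iint\one_E(x)\,\one_\Omega(x+y)\,\one_\Omega(x-\tau y)\,K(y)\,dx\,dy\right)\frac{d\tau}{\sqrt\tau}.
\]
Since $\int\rho^Nd\sigma=1$, we have $K^*(y)=|y|^{1-N}$. Apply \eqref{BLL} for each $\tau$. The resulting upper bound is the same expression for $E^*$, $\Omega^*$ and $\rho\equiv1$, which equals $\int_{E^*}\phi\,dx$. This proves \eqref{maj}.

For $t\geq0$, it follows that
\[
\int_{\R^N}(\Phi_\rho-t)_+dx=\sup_{|E|<\infty}\int_E(\Phi_\rho-t)\,dx\leq\int_{\R^N}(\phi-t)_+dx.
\]
Finally, $F(s)=\int_{[0,\infty)}(s-t)_+\,d\mu(t)$ for some positive measure $\mu$.
\end{proof}

We also need two pointwise estimates.

\begin{lemma}\label{L3}
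Suppose that $R=1$. For every $x\in\R^N$,
\begin{align}
\Phi(x)&\leq1-\frac{N-1}{4N^2}\left(\frac{|\Omega\,\triangle\,B_1(x)|}{\omega_N}\right)^2,\label{pt1}\\
|\Phi(x)-\phi(x)|&\leq2\left(\frac{|\Omega\,\triangle\,B_1|}{\omega_N}\right)^{1/(2N)}.\label{pt2}
\end{align}
\end{lemma}

\begin{proof}
Since $s^{-1/2}$ decreases, $\ell_\theta^D(x)^2\leq|\{s>0:x+s\theta\in D\}|$. Hence
\begin{equation}\label{l2}
\int_{\Sp}\ell_\theta^D(x)^2d\sigma\leq\frac1{N\omega_N}\int_D\frac{dy}{|y-x|^{N-1}}\leq\left(\frac{|D|}{\omega_N}\right)^{1/N}.
\end{equation}
Let $\alpha=|\Omega\,\triangle\,B_1(x)|/(2\omega_N)$. The parts of $\Omega$ inside and outside $B_1(x)$ have measures $(1-\alpha)\omega_N$ and $\alpha\omega_N$. The middle integral in \eqref{l2}, with $D=\Omega$, is largest when the first part is a ball about $x$ and the second is an annulus adjacent to $B_1(x)$. By the Cauchy-Schwarz inequality and the binomial series,
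\[
\Phi(x)\leq(1-\alpha)^{1/N}+(1+\alpha)^{1/N}-1\leq1-\frac{N-1}{N^2}\,\alpha^2.
\]
This is \eqref{pt1}. For \eqref{pt2}, take $D=\Omega\,\triangle\,B_1$. Then
\[
\big|\ell_\theta^\Omega\ell_{-\theta}^\Omega-\ell_\theta^{B_1}\ell_{-\theta}^{B_1}\big|\leq\ell_\theta^D\ell_{-\theta}^\Omega+\ell_\theta^{B_1}\ell_{-\theta}^D,
\]
and we conclude by the Cauchy-Schwarz inequality and \eqref{l2}.
\end{proof}

\section{Proofs of main results}

The inequality \eqref{SV} follows quickly from Section 2. Its equality cases are treated after Theorem \ref{T4}.

\begin{proof}[Proof of Theorem \ref{T2}]
Integrating \eqref{dir} in $\theta$ and using \eqref{avg} gives \eqref{HR}. The case $k=0$ is \eqref{R}.

Now let $\Omega=\{|Mx|<1\}$ with $M$ invertible, and let $u=(1-|Mx|^2)^m$. Along a chord of direction $\theta$, the quadratic polynomial $1-|Mx|^2$ vanishes at both endpoints and has leading coefficient $-|M\theta|^2$. Therefore
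\begin{equation}\label{ell}
u=|M\theta|^{2m}p_\theta^{\,m}.
\end{equation}
By Lemma \ref{L1}, equality holds in \eqref{dir} for every $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Combine \eqref{means} with Lemma \ref{L2} for $\rho\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, inequality \eqref{SV}]
By the Cauchy-Schwarz inequality and \eqref{R},
\begin{equation}\label{CS}
\left(\int_\Omega|u|\,dx\right)^2\leq\int_\Omega\Pm^{\,m}dx\int_\Omega\frac{|u|^2}{\Pm^{\,m}}\,dx\leq\frac1{\kappa_m}\int_\Omega\Pm^{\,m}dx\int_\Omega|\nabla^mu|^2dx.
\end{equation}
Theorem \ref{T3} with $F(s)=s^{2m}$, together with \eqref{Tball}, gives $\int_\Omega\Pm^{\,m}dx\leq\kappa_mT_m(\Omega^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
We use a star body adapted to $u$, as Haddad and Ludwig do for affine inequalities in \cite{HL}. By Plancherel's theorem, $\theta\mapsto\|\partial_\theta^mu\|_2$ is continuous and positive. Let $\rho(\theta)=b\,\|\partial_\theta^mu\|_2^{-1/m}$, where $b>0$ is chosen so that $\int\rho^Nd\sigma=1$. Then
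\[
\int_{\Sp}\rho^{N+2m}\|\partial_\theta^mu\|_2^2\,d\sigma=b^{2m}=\frac{(2m)!}{\kappa_m}\,\mathcal E_m(u).
\]
Jensen's inequality for the probability measure $\rho^Nd\sigma$, applied to $\sqrt{p_\theta}/\rho$, shows that on $\Omega$
\[
\int_{\Sp}\rho^{N+2m}p_\theta^{-m}d\sigma\geq\left(\int_{\Sp}\rho^{N-1}\sqrt{p_\theta}\,d\sigma\right)^{-2m}\geq\Phi_\rho^{-2m}.
\]
Hence \eqref{dir} with $k=0$ yields $\mathcal E_m(u)\geq\kappa_m\int_\Omega|u|^2\Phi_\rho^{-2m}dx$. By Lemma \ref{L2}, $\int\Phi_\rho^{2m}dx\leq\kappa_mT_m(\Omega^*)$. We conclude by the Cauchy-Schwarz inequality.

For the equality case we may assume $\det M=1$, so that $R=1$. From \eqref{ell} and equality in \eqref{dir},
\begin{equation}\label{ell2}
\|\partial_\theta^mu\|_2^2=(2m)!\,|M\theta|^{2m}\int_\Omega u\,dx,\qquad\int_\Omega u\,dx=\kappa_mT_m(B_1).
\end{equation}
Since $\int|M\theta|^{-N}d\sigma=|\Omega|/\omega_N=1$, we get $\mathcal E_m(u)=\kappa_m\int_\Omega u\,dx$, which gives equality.
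\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By scaling, let $R=1$. Set $h=\sqrt{\Pm}$ and $q_\theta=\sqrt{p_\theta}$ on $\Omega$, and extend both by zero. Let $\delta>0$ be any number such that
\[
\int_{\R^N}\phi^{2m}dx-\int_{\R^N}h^{2m}dx\leq\delta.
\]
In view of \eqref{CS}, it is enough to prove that $\As(\Omega)\leq C\sqrt\delta$. Here and below, $C$ denotes computable constants that depend only on $N$ and $m$. Since $\As(\Omega)\leq2$, we may assume that $\delta$ is smaller than a constant of the same kind. By \eqref{means} and Lemma \ref{L2},
\begin{equation}\label{two}
\int_{\R^N}(\phi^{2m}-\Phi^{2m})\,dx\leq\delta,\qquad\int_{\R^N}(\Phi^{2m}-h^{2m})\,dx\leq\delta.
\end{equation}
Also, $h\leq\Phi\leq1$ by \eqref{pt1}.

\medskip\noindent\emph{Step 1: $\Phi$ is close to $\phi$.}
By \eqref{maj}, $\int_{B_r}(\phi-\Phi^*)\,dx\geq0$ for every $r$. The layer cake formula then gives $\int(\Phi^*)^{2m-1}(\phi-\Phi^*)\,dx\geq0$. For $s,t\geq0$,
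\[
t^{2m}-s^{2m}-2m\,s^{2m-1}(t-s)=(t-s)^2\sum_{j=0}^{2m-2}(j+1)s^jt^{2m-2-j}\geq t^{2m-2}(t-s)^2.
\]
Take $s=\Phi^*$ and $t=\phi$, integrate, and use \eqref{two}. We obtain $\int_{B_1}\phi^{2m-2}(\phi-\Phi^*)^2dx\leq\delta$, and therefore
\begin{equation}\label{s1}
\int_{B_{1/2}}|\Phi^*-\phi|\,dx\leq C\sqrt\delta.
\end{equation}
Averaging over $B_r$ with $r=\delta^{1/(2N+4)}$ shows that $\sup\Phi\geq1-C\delta^{1/(N+2)}$. After a translation of $\Omega$, we may assume that $\Phi(0)\geq1-C\delta^{1/(N+2)}$. Now \eqref{pt1} at $x=0$, followed by \eqref{pt2}, gives
\begin{equation}\label{s2}
\sup_{\R^N}|\Phi-\phi|\leq C\delta^{1/(4N(N+2))}.
\end{equation}
In particular, $3/4\leq\Phi\leq1$ on $B_{1/2}$.

\medskip\noindent\emph{Step 2: $q_\theta$ is almost independent of $\theta$.}
We claim that at every point of $B_{1/2}$,
\[
\left(\int_{\Sp}|q_\theta-\Phi|\,d\sigma\right)^2\leq8\,\Phi\,(\Phi-h).
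\]
Recall that $\int q_\theta\,d\sigma\leq\Phi$. If $h<\Phi/2$, the left side is at most $4\Phi^2$, and the claim follows. If $h\geq\Phi/2$, then the point lies in $\Omega$ and $\int q_\theta^{-1}d\sigma\leq h^{-1}$. Hence
\[
\int_{\Sp}\frac{(q_\theta-\Phi)^2}{q_\theta}\,d\sigma\leq-\Phi+\frac{\Phi^2}{h}\leq2(\Phi-h),
\]
and the claim follows from the Cauchy-Schwarz inequality.

Write lines as $L=y+\R\theta$ with $y\in\theta^\perp$, parametrize them by $t\mapsto y+t\theta$, and let $dL=dy\,d\sigma(\theta)$. Define
\[
e(L)=\int_{L\cap B_{1/2}}|q_\theta-\Phi|\,dt.
\]
On $B_{1/2}$ we have $\Phi-h\leq C(\Phi^{2m}-h^{2m})$. So the claim and \eqref{two} give
\begin{equation}\label{s3}
\int e(L)\,dL\leq C\sqrt\delta.
\end{equation}

\medskip\noindent\emph{Step 3: most lines cross $B_{3/8}$ within a single chord.}
Call $L$ \emph{good} if it meets $B_{1/4}$ and $e(L)<1/600$. For such a line, let $Z$ be the set of points of $L\cap B_{1/2}$ where $q_\theta\notin[1/2,2]$. Since $|q_\theta-\Phi|\geq1/4$ on $Z$, we have $|Z|<1/150$.

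Suppose that some $t_0\in L\cap B_{3/8}$ is not in $\Omega$, and let $I=(t_0,t_0+1/8)\subset L\cap B_{1/2}$. Each $t\in I\setminus Z$ lies in a chord $(a,b)$ with $a\geq t_0$ and
\[
1/4\leq(t-a)(b-t)\leq4.
\]
As $t-a<1/8$, we have $b-t\geq2$. Thus all points of $I\setminus Z$ lie in the same chord, and any two of them satisfy
\[
\frac{t'-a}{t-a}\leq16\,\frac{b-t}{b-t'}\leq17.
\]
It follows that $|I\setminus Z|\leq\frac{16}{17}|I|$. Then $|Z|\geq1/136$, a contradiction.

So the segment $L\cap B_{3/8}$, whose length exceeds $1/2$, lies in one chord $(a,b)$. It contains a point outside $Z$ at distance at least $1/5$ from its two ends. At that point $d_{\pm\theta}\leq20$. Hence $b-a\leq40$, and $q_\theta\leq20$ on the chord. Define the polynomial $\pi_L(t)=(t-a)(b-t)$ on the whole line $L$. We have shown that
\begin{equation}\label{s4}
\int_{L\cap B_{3/8}}|\pi_L-\Phi^2|\,dt\leq21\,e(L)\quad\text{for good }L.
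\end{equation}

\medskip\noindent\emph{Step 4: $\Phi^2$ is almost a quadratic polynomial.}
Let $\Psi=\Phi^2+|x|^2$. For every line $L$ that meets $B_{1/4}$, there is an affine function $g_L$ on $L$ such that
\begin{equation}\label{s5}
\int_{L\cap B_{1/4}}|\Psi-g_L|\,dt\leq C\,e(L).
\end{equation}
If $L$ is good, we take $g_L=\pi_L+|x|^2$. Otherwise $e(L)\geq1/600$, and we take $g_L=0$.

Fix a nonnegative $\zeta\in C_0^\infty(B_{1/4})$ with integral $1$. For $x\in B_{1/4}$, set
\[
\Psi_1(x)=\int\left[2\Psi\Big(\frac{x+z}2\Big)-\Psi(z)\right]\zeta(z)\,dz.
\]
Use polar coordinates for $z$ about $x$, whose Jacobian is bounded. Second differences annihilate $g_L$, so \eqref{s5} and \eqref{s3} give
\begin{align*}
\int_{B_{1/4}}|\Psi-\Psi_1|\,dx&\leq C\int\iint_{x,z\in L\cap B_{1/4}}\left|\Psi(x)-2\Psi\Big(\frac{x+z}2\Big)+\Psi(z)\right|dx\,dz\,dL\\
&\leq C\sqrt\delta,
\end{align*}
where the inner integrals are taken with respect to length. Moreover, $\Psi_1$ is smooth and
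\[
\partial_\theta^2\Psi_1(x)=2^{N+1}\int\Psi(w)\,(\partial_\theta^2\zeta)(2w-x)\,dw.
\]
The function $w\mapsto\zeta(2w-x)$ is supported in $B_{1/4}$. On each line $L$ parallel to $\theta$, we may thus replace $\Psi$ by $\Psi-g_L$ in this integral. Hence
\[
|\partial_\theta^2\Psi_1(x)|\leq C\int_{\theta^\perp}e(y+\R\theta)\,dy.
\]
We integrate this in $\theta$. Since $M\mapsto\int|\theta\cdot M\theta|\,d\sigma$ is a norm on symmetric matrices, the Hessian of $\Psi_1$ is bounded by $C\sqrt\delta$ on $B_{1/4}$. So there is an affine function $g$ on $\R^N$ such that $Q=g-|x|^2$ satisfies
\begin{equation}\label{s6}
\int_{B_{1/4}}|\Phi^2-Q|\,dx\leq C\sqrt\delta.
\end{equation}
By \eqref{s2}, $g$ is close to the constant $1$. Therefore $Q=r_1^2-|x-x_1|^2$, with $|x_1|\leq1/10$ and $|r_1-1|\leq1/10$.

\medskip\noindent\emph{Step 5: $\Omega$ almost contains $B'=B_{r_1}(x_1)$.}
Let $L$ meet $B_{1/8}$, and put
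\[
e'(L)=e(L)+\int_{L\cap B_{1/4}}|\Phi^2-Q|\,dt.
\]
We claim that the length of $L\cap(B'\setminus\Omega)$ is at most $C\,e'(L)$. This is trivial if $L$ is not good.

If $L$ is good, then $\pi_L-Q$ is affine on $L$. By \eqref{s4}, its $L^1$ norm on $L\cap B_{1/4}$ is at most $21\,e'(L)$, and this segment has length at least $\sqrt3/4$. Hence $|\pi_L-Q|\leq C\,e'(L)$ on $L\cap B'$. At points of $L\setminus\Omega$ we have $\pi_L\leq0$. Consequently
\[
0<Q\leq C\,e'(L)\quad\text{on }L\cap(B'\setminus\Omega).
\]
The segment $L\cap B'$ has length greater than $1$, so on it $Q$ is at least half the distance to its endpoints. The claim follows.

For each point of $B'$, the directions of the lines through it that meet $B_{1/8}$ form a set of $\sigma$-measure at least $1/C$. Integrating the claim over such lines and using \eqref{s3} and \eqref{s6}, we get
\begin{equation}\label{s7}
|B'\setminus\Omega|\leq C\sqrt\delta.
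\end{equation}

\medskip\noindent\emph{Step 6: the radius.}
By \eqref{s2}, the values of $\Phi$ on $B_{1/8}$ exceed all its values outside $B_{1/4}$. So there is a set $E\subset B_{1/4}$ with $|E|=|B_{1/8}|$ and $\int_E\Phi^2dx=\int_{B_{1/8}}(\Phi^*)^2dx$. By \eqref{s1} and \eqref{s6},
\[
\int_{B_{1/8}}(1-|x|^2)\,dx-C\sqrt\delta\leq\int_EQ\,dx\leq\int_{B_{1/8}}(r_1^2-|x|^2)\,dx.
\]
Thus $r_1\geq1-C\sqrt\delta$. Together with \eqref{s7}, this gives $|B_1(x_1)\setminus\Omega|\leq C\sqrt\delta$. As $|\Omega|=|B_1|$, we conclude that $\As(\Omega)\leq C\sqrt\delta$.

\medskip
It remains to check that the exponent is optimal. Take $M=\operatorname{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)$, $\Omega=\{|Mx|<1\}$ and $u=(1-|Mx|^2)^m$. By \eqref{avg} and \eqref{ell2},
\[
\frac{\left(\int_\Omega u\,dx\right)^2}{\int_\Omega|\nabla^mu|^2dx}=\frac{T_m(B_1)}{\int|M\theta|^{2m}d\sigma}=T_m(B_1)\big(1+O(\varepsilon^2)\big),
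\]
because the integral over the sphere is a smooth even function of $\varepsilon$. On the other hand, $\As(\Omega)$ is comparable to $|\varepsilon|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}, cases of equality]
Suppose that equality holds in \eqref{SV} for some $u\neq0$. By Theorem \ref{T4}, $\Omega$ coincides with a ball $B=B_R(x_0)$ up to a null set. Since $\Omega$ is open, $\Omega\subset B$, and so $u\in H_0^m(B)$.

Now apply \eqref{CS} on $B$, where $\Pm=R^2-|x-x_0|^2$. Equality in the Cauchy-Schwarz inequality forces $|u|=c\,\Pm^{\,m}$ for some $c>0$. The function $u/\Pm^{\,m}$ belongs to $H^1_{\rm loc}(B)$ and takes only the values $\pm c$, so it is constant. The converse follows from \eqref{Tball} and the identity $(-\Delta)^m(R^2-|x-x_0|^2)^m=\kappa_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $R=1$. By \eqref{R}, \eqref{means} and \eqref{pt1},
\[
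\lambda_m(\Omega)\geq\kappa_m\left(1-\frac{N-1}{4N^2}\,\As(\Omega)^2\right)^{-2m}\geq\kappa_m\exp\left(\frac{(N-1)\,m}{2N^2}\,\As(\Omega)^2\right).
\]
For the ball we use the test function $U=(1-|x|^2)^m$. Since
\[
\int_{B_1}(1-|x|^2)^ndx=\omega_N\prod_{j=1}^n\frac{j}{j+N/2}\qquad\text{and}\qquad\sum_{j=m+1}^{2m}\frac1j\leq\log2,
\]
we obtain
\[
\lambda_m(B_1)\leq\kappa_m\,\frac{\int_{B_1}U\,dx}{\int_{B_1}U^2dx}=\kappa_m\prod_{j=m+1}^{2m}\left(1+\frac N{2j}\right)\leq2^{N/2}\kappa_m.
\]
The two estimates give the result.
\end{proof}

\end{document}
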